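\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

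\title[Cubic moment in the level aspect]{Cubic moment of Hecke--Maass newforms in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be squarefree, and let $f,g$ be $L^2$-normalized Hecke--Maass newforms of level $q^2$ with bounded eigenvalues. We prove that the cubic moment of $f$ and the joint moment of $f^2g$ tend to zero as $q\to\infty$, as the random wave model predicts. This holds for every individual form, with a power saving, and against every bounded test function pulled back from the modular surface by $z\mapsto qz$. We also prove the essentially optimal bound $\|f\|_4\ll q^{\varepsilon}$. The main ingredient is a bound for tensor squares of arbitrary vectors in representations of $\PGL(2,\F_p)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb H$ be the upper half plane. Put $\X_N=\Gamma_0(N)\backslash\mathbb H$ and $\X=\X_1$. On each of these surfaces $\mathrm d\mu$ denotes the hyperbolic measure scaled to have total mass one. We fix $\Lambda>0$. By a \emph{newform} of level $N$ we mean a real-valued cuspidal Hecke--Maass newform on $\X_N$ with Laplace eigenvalue at most $\Lambda$ and $\int f^2\dd\mu=1$. Implied constants may depend on $\Lambda$ and $\varepsilon$.

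The random wave model of Berry \cite{Be}, tested on $\X$ by Hejhal and Rackner \cite{HR}, predicts Gaussian values for eigenfunctions of large eigenvalue. Abert, Bergeron and Le Masson \cite{ABL} discuss the analogous prediction when the eigenvalue stays bounded and the surface grows. For the moments of order three and four it leads to the following statement, a level analogue of the conjecture of Hua, Huang and Li \cite{HHL}.

\begin{conjecture}\label{conj}
Let $f,g$ be newforms of level $N$. As $N\to\infty$,
\[
\int_{\X_N}f^3\dd\mu=o(1),\qquad \int_{\X_N}f^2g\dd\mu=o(1),\qquad \int_{\X_N}f^4\dd\mu=3+o(1).
\]
\end{conjecture}

In the eigenvalue aspect the cubic moment is known to vanish. Watson \cite{Wa} treated the constant test function, Huang \cite{Hu} allowed smooth test functions, and Guo \cite{Gu} improved the exponent and treated joint moments. Wang and Zhang \cite{WZ} study cubic moments on more general surfaces. The bound $\|f\|_4\ll t_f^{\varepsilon}$ on $\X$, in terms of the spectral parameter $t_f$, is due to Ki \cite{Ki}.

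Less is known in the level aspect. Nelson, Pitale and Saha \cite{NPS} proved equidistribution of mass for holomorphic newforms. Blomer \cite{Bl} obtained an essentially optimal bound for the fourth moment on average over Maass forms of prime level. For individual forms, Buttcane and Khan \cite{BK} (holomorphic forms of prime level) and Marshall \cite{Ma} (Maass forms on compact quotients) bounded $L^p$-norms by positive powers of the level.

In this paper we prove the two cubic statements of Conjecture \ref{conj} for all levels $N=q^2$ with $q$ squarefree. For these levels we also determine the fourth moment up to a factor $N^\varepsilon$. We do not obtain the constant $3$, and our method does not apply to squarefree levels.

\subsection{The cubic moment of newforms}
From now on $q$ is squarefree. The map $z\mapsto qz$ defines a covering $\X_{q^2}\to\X$, the split Cartan covering. We pull back test functions along it.

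\begin{theorem}\label{cubic}
For every newform $f$ of level $q^2$ and every bounded measurable function $\psi$ on $\X$, we have
\[
\int_{\X_{q^2}}\psi(qz)f(z)^3\dd\mu\ll\|\psi\|_\infty\, q^{-1/16+\varepsilon}.
\]
\end{theorem}

\subsection{The joint cubic moment of newforms}
The exponent is usually better than $1/16$. Let $f,g$ be newforms of level $q^2$ and let $p\ge5$ divide $q$. Suppose that the local component of $f$ at $p$ is a principal series whose inducing characters restrict to $\nu,\nu^{-1}$ on the units. Suppose also that the local component of $g$ is a subquotient of a principal series attached in the same way to $\nu^2,\nu^{-2}$. Then we call $p$ \emph{resonant}. Write $q=q_1q_2$, where $q_2$ is the product of the resonant primes.

\begin{theorem}\label{joint}
For all newforms $f,g$ of level $q^2$ and every bounded measurable function $\psi$ on $\X$, we have
\[
\int_{\X_{q^2}}\psi(qz)f(z)^2g(z)\dd\mu\ll\|\psi\|_\infty\, q^{\varepsilon}\min\{q_1^{-1/4},\,q^{-1/16}\}.
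\]
\end{theorem}

Theorem \ref{cubic} is the case $f=g$. In that case resonance means that $\nu$ has order three, which gives the following corollary.

\begin{corollary}
The bound in Theorem \ref{cubic} improves to $\|\psi\|_\infty q^{-1/4+\varepsilon}$ if $q$ has no prime factor $p\equiv1\pmod 3$. The same holds if $f$ is the twist of a form of level one by a quadratic character of conductor $q$.
\end{corollary}

\subsection{The $L^4$-norm of newforms}
\begin{theorem}\label{fourth}
For every newform $f$ of level $q^2$, we have $\int_{\X_{q^2}}f^4\dd\mu\ll q^\varepsilon$.
\end{theorem}

We estimate the moments on each fibre of the covering. There $f$ is a matrix coefficient of an irreducible representation of $\PGL(2,\mathbb Z/q\mathbb Z)$. One of its two vectors is fixed by the diagonal torus, and we know little about the other. The next two propositions deal with these vectors.

Let $p\geq5$. Call an irreducible representation of $\PGL(2,\F_p)$ \emph{primitive} if it is neither one-dimensional nor the Steinberg representation $\St$. Call a pair $(\pi,\tau)$ of primitive representations \emph{resonant} if $\pi$ is the principal series induced from $(\nu,\nu^{-1})$ and $\tau$ occurs in the one induced from $(\nu^2,\nu^{-2})$. Let $P_\tau$ be the projection onto the $\tau$-isotypic component.

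\begin{proposition}\label{torus}
Let $\pi$ be primitive, and let $v^\circ\in\pi$ be a unit vector fixed by the diagonal torus. For every irreducible $\tau$, we have
\[
\|P_\tau(v^\circ\otimes v^\circ)\|^2=\|P_\tau(v^\circ\otimes \overline{v^\circ})\|^2\ll p^{-1}.
\]
\end{proposition}

\begin{proposition}\label{arbitrary}
Let $\pi,\tau$ be primitive, with $(\pi,\tau)$ not resonant. For every unit vector $v\in\pi$, we have
\[
\|P_\tau(v\otimes v)\|^2\ll p^{-1/2}.
\]
\end{proposition}

\begin{remark}
The trivial bound in Proposition \ref{arbitrary} is $1$. For a resonant pair with $\nu^4\ne1$ it is attained by an eigenvector of the Borel subgroup. We show that such vectors are the only obstruction, and we exclude them by Saha's sup-norm bound \cite{Sa}.
\end{remark}

As in \cite{Gu}, Cauchy--Schwarz reduces the cubic moment to the mass of $f^2$ in the part of the spectrum that contains $\psi g$. Here that part is an isotypic component. We bound the mass by comparing two decompositions of an invariant quadrilinear form, a device used by Bernstein and Reznikov \cite{BR} for $\PGL(2,\mathbb R)$. The transition kernel is a finite field analogue of the kernel in the spectral reciprocity formula of Blomer, Li and Miller \cite{BLM}. Its cancellation comes from the work of Deligne and Katz. No bound for central $L$-values is needed.

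\medskip
\textbf{Structure of this paper.}
In \S\ref{sec:2} we collect facts on representations, exponential sums and newforms. In \S\ref{sec:3} we prove a Plancherel formula and a reciprocity formula for Bessel functions. Propositions \ref{torus} and \ref{arbitrary} are proved in \S\ref{sec:4} and \S\ref{sec:5}. In \S\ref{sec:6} we bound the mass of a newform on a fibre. In \S\ref{sec:7} we deduce Theorems \ref{joint} and \ref{fourth}.

\section{Preliminaries}\label{sec:2}

We write $\Av_k$ for the average over a finite group and $d_\pi=\dim\pi$. Representations are unitary, and inner products are linear in the first variable. For any representation $\rho$, Schur orthogonality gives
\begin{equation}\label{schur}
\Av_k|\langle\rho(k)P_\tau x,y\rangle|^2\le d_\tau^{-1}\|P_\tau x\|^2\|P_\tau y\|^2 .
\end{equation}

\subsection{Representations of $\PGL(2,\F_p)$}
A reference for this subsection is \cite{PS}. Let $p\ge5$, $G_p=\PGL(2,\F_p)$ and $\ee(x)=e^{2\pi ix/p}$. Put
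\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad t(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $U=\{n(x)\}$, $T=\{t(y)\}$ and $B=TU$.

The group $G_p$ has two one-dimensional representations. We call the other irreducible representations \emph{generic}. A generic $\pi$ has a parameter $(E,\theta)=(E_\pi,\theta_\pi)$, where $E$ is $\F_p\times\F_p$ or $\F_{p^2}$ and $\theta$ is a character of $E^\times/\F_p^\times$.
\begin{itemize}
\item If $E=\F_p\times\F_p$, write $\theta(z_1,z_2)=\nu(z_1/z_2)$ and put $\epsilon_\pi=1$. For $\nu^2\ne1$, $\pi$ is a principal series and $d_\pi=p+1$. For $\nu^2=1$, $\pi=\St\otimes(\nu\circ\det)$ and $d_\pi=p$.
\item If $E=\F_{p^2}$, put $\epsilon_\pi=-1$. Then $\theta^2\neq1$, $\pi$ is cuspidal and $d_\pi=p-1$.
\end{itemize}
Thus $\pi$ is primitive exactly when $\theta\ne1$. Let $\Nm$, $\Tr$ and $z\mapsto\bar z$ be the norm, trace and conjugation of $E$. Note that $\theta(\bar z)=\overline{\theta(z)}$.

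For a nonscalar matrix $k$ of trace $x$ and determinant $y$, we have
\begin{equation}\label{character}
\tr\pi(k)=\epsilon_\pi\sum_{\Tr z=x,\ \Nm z=y}\theta(z),
\end{equation}
except that $\nu(y)$ is subtracted when $d_\pi=p$. All characters are real, and they are bounded by $2$ away from the identity. Hence each irreducible representation occurs $O(1)$ times in $\pi\otimes\pi$.

A generic $\pi$ has a unit vector $\xi_1$, unique up to a scalar, with $\pi(n(x))\xi_1=\ee(x)\xi_1$. For $a\in\F_p^\times$ put $\xi_a=\pi(t(a^{-1}))\xi_1$. Then $n(x)$ acts on $\xi_a$ by $\ee(ax)$, and we say that $\xi_a$ has \emph{weight} $a$. The $\xi_a$ form an orthonormal basis of the orthogonal complement of $\pi^U$, and this complement is irreducible under $B$. The space $\pi^U$ has dimension $d_\pi-p+1\le2$, and $T$ acts on it through $\nu^{\pm1}$. So for primitive $\pi$ the $T$-fixed vectors form a line, spanned by
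\[
v^\circ=(p-1)^{-1/2}\sum_{a\ne0}\xi_a .
\]
For a principal series, let $\delta^+,\delta^-$ be unit $B$-eigenvectors spanning $\pi^U$.

\subsection{Kloosterman sums and hypergeometric sums}
Let $A$ be a product of copies of $\F_p$ and $\F_{p^2}$, of dimension $n\in\{2,4\}$ over $\F_p$. For a character $\Theta$ of $A^\times$ and $x\in\F_p^\times$, put
\[
\Kl(A,\Theta;x)=p^{-(n-1)/2}\sum_{\Nm z=x}\Theta(z)\ee(\Tr z).
\]
Write $\Kl_2(x)=\Kl(\F_p\times\F_p,1;x)$. Composing $\Theta$ with the norm from $A\otimes\F_{p^2}\cong\F_{p^2}^n$ to $A$ gives a multiset of $n$ characters of $\F_{p^2}^\times$, which we call the \emph{exponents}. The exponents of $(E_\pi,\theta_\pi)$ are $\vartheta_\pi,\vartheta_\pi^{-1}$. Here $\vartheta_\pi=\theta_\pi$ in the cuspidal case, and $\vartheta_\pi=\nu\circ\Nm$ otherwise.

\begin{lemma}[Katz]\label{katz}
\begin{enumerate}
\item Up to sign, $\Kl(A,\Theta;\cdot)$ is the trace function of a lisse, geometrically irreducible sheaf of rank $n$ on $\mathbb G_m$, pure of weight $0$. Its slopes at $\infty$ equal $1/n$. It is tame at $0$, and the characters of its local monodromy there are the exponents.
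\item Let $n=2$ and let both exponents be nontrivial. Up to sign,
\[
H(A,\Theta;y)=p^{-1/2}\sum_{x\neq0}\Kl(A,\Theta;x)\Kl_2(xy),\qquad y\ne0,1,
\]
is the trace function of a lisse, tame, geometrically irreducible sheaf of rank $2$ on $\mathbb G_m\setminus\{1\}$, pure of weight $0$. Its local monodromy at $0$ is unipotent and nontrivial.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) see \cite[4.1.1, 7.4.1, 8.8.5]{Ka1}. The sum in (2) is the trace function of a multiplicative convolution defined over $\F_p$. Geometrically it is the hypergeometric sheaf of type $(2,2)$ with trivial characters at $0$ and nontrivial characters at $\infty$. Now apply \cite[Theorem 8.4.2]{Ka2}.
\end{proof}

The next lemma is an instance of the standard method for sums of products of trace functions; see \cite{FKM}.

\begin{lemma}\label{deligne}
If $(A,\Theta)$ and $(A',\Theta')$ have dimension $4$ and different multisets of exponents, then
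\begin{equation}\label{two}
\sum_{x\ne0}\Kl(A,\Theta;x)\overline{\Kl(A',\Theta';x)}\ll p^{1/2}.
\end{equation}
If $\pi$ and $\tau$ are primitive, then
\begin{equation}\label{three}
\sum_{y\ne0,1}H(E_\pi,\theta_\pi;y)^2H(E_\tau,\theta_\tau;y)\ll p^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The ranks, the numbers of singularities and the Swan conductors are bounded. By Deligne's theorem \cite{De} and the Euler--Poincar\'e formula, it suffices to show that the tensor products have no geometric coinvariants.

In \eqref{two} the two sheaves are geometrically irreducible and have different monodromy at $0$. In \eqref{three}, let $\mathcal H$ be the sheaf attached to $\pi$. Its geometric monodromy group is irreducible and contains a nontrivial unipotent element, so it contains $\SL(2)$. Thus $\mathcal H\otimes\mathcal H$ is a sum of irreducible sheaves of ranks $1$ and $3$. Neither is dual to the irreducible sheaf of rank $2$ attached to $\tau$.
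\end{proof}

\subsection{Automorphic forms}
Let $f$ be a newform of level $q^2$, and let $\Pi$ be its automorphic representation. The function $f(z/q)$ is invariant under the elements of $\SL(2,\mathbb Z)$ that are diagonal modulo $q$. Its adelic lift $\varphi_f$ is a translate of the newvector. By newform theory, it spans the space of weight zero vectors in $\Pi$ fixed by all elements of $\GL(2,\widehat{\mathbb Z})$ that are diagonal modulo $q$.

The right translates of $\varphi_f$ by $\GL(2,\widehat{\mathbb Z})$ span a representation $\pi$ of
\[
G_q=\PGL(2,\mathbb Z/q\mathbb Z)=\prod_{p\mid q}G_p .
\]
We give it the Petersson norm for the probability measure. In a decomposition of $\pi$ into irreducible summands, $\varphi_f$ has a nonzero torus-fixed projection to each summand. The torus-fixed vectors form a line, so $\pi=\bigotimes\pi_p$ is irreducible and $\varphi_f=\bigotimes v_p^\circ$.

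For $p\ge5$ the factor $\pi_p$ is primitive. Indeed, it has a $T$-fixed vector, and it has no $B$-fixed vector because $\Pi_p$ has conductor $p^2$. If $\tau$ is attached to $g$ in the same way, then $p$ is resonant exactly when $(\pi_p,\tau_p)$ is. For $r\mid q$ we write $\pi_r=\bigotimes_{p\mid r}\pi_p$.

We view $\phi\in\pi$ as a function of $(z,k)\in\mathbb H\times G_q$. For each $z$ there is a unique vector $v_z\in\pi$ such that
\begin{equation}\label{fibre}
\phi(z,k)=d_\pi^{1/2}\langle\pi(k)\phi,v_z\rangle\qquad\text{for all }\phi\in\pi,\ k\in G_q.
\end{equation}
In particular $\Av_k|\varphi_f(z,k)|^2=\|v_z\|^2$. By strong approximation, for integers $i,j\geq0$,
\begin{equation}\label{unfold}
\int_{\X_{q^2}}\psi(qz)f(z)^ig(z)^j\dd\mu=\int_\X\psi(z)\,\Av_k\,\varphi_f(z,k)^i\varphi_g(z,k)^j\dd\mu .
\end{equation}

\subsection{Rankin--Selberg bounds and sup-norm bounds}
Let $\lambda_f(n)$ be the Hecke eigenvalues of $f$.

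\begin{lemma}[\cite{Iw,HL}]\label{rs}
The series $L_q(s)=\sum_{(n,q)=1}\lambda_f(n)^2n^{-s}$ satisfies
\[
L_q(1+\varepsilon)\ll q^\varepsilon,\qquad \operatorname*{Res}_{s=1}L_q(s)\gg q^{-\varepsilon}.
\]
\end{lemma}

\begin{lemma}[\cite{Sa}]\label{saha}
Let $F$ be a cuspidal Hecke--Maass newform of weight zero, level $N$ and eigenvalue at most $\Lambda$, with nebentypus of conductor $M$. Normalize it in $L^2$ for the probability measure. Let $N_0$ be the largest integer with $N_0^2\mid N$, and put $N_1=N/N_0$. If $M\mid N_1$, then
\[
\|F\|_\infty\ll N_0^{1/6}N_1^{1/3}N^\varepsilon .
\]
\end{lemma}

\section{Plancherel formula and reciprocity formula}\label{sec:3}

In this section $p\ge5$, and $\chi$ runs over the characters of $\F_p^\times$.

\subsection{Bessel functions and the Plancherel formula}
For generic $\pi$ put $j_\pi(y)=\langle\pi(t(y)w)\xi_1,\xi_1\rangle$. Since $w\,t(a^{-1})=t(a)w$ in $G_p$, we have
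\begin{equation}\label{besselentry}
\langle\pi(t(x)w)\xi_a,\xi_b\rangle=j_\pi(xab).
\end{equation}
Also $j_\pi(y)=p^{-1}\sum_x\ee(-x)\tr\pi(t(y)wn(x))$, and $t(y)wn(x)$ has trace $x$ and determinant $y$. So \eqref{character} gives
\begin{equation}\label{bessel}
j_\pi(y)=\epsilon_\pi p^{-1/2}\Kl(E_\pi,\theta_\pi;y).
\end{equation}
The substitutions $z\mapsto\bar z$ and $z\mapsto-z$ show that this sum is unchanged when $\theta$ or $\ee$ is inverted. Hence $j_\pi$ is real. Moreover $j_\pi^2\le4/p$ by Lemma \ref{katz}, and $\sum_yj_\pi(y)^2\le1$ by \eqref{besselentry}.

For a character $\Theta$ of $E^\times$ let $\mathfrak g(\Theta)=\sum_{z\in E^\times}\Theta(z)\ee(\Tr z)$, so that $|\mathfrak g(\Theta)|\le p$. Write $\chi_E=\chi\circ\Nm$ and
\[
\gamma_\pi(\chi)=\sum_{y\ne0}j_\pi(y)\chi(y)=\epsilon_\pi p^{-1}\mathfrak g(\theta\chi_E).
\]
Then $|\gamma_\pi(\chi)|\le1$ and $\gamma_\pi(\bar\chi)=\overline{\gamma_\pi(\chi)}$. In any representation $\rho$ of $G_p$ we have the contraction
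\[
\Gamma_\chi=\sum_{\sigma\text{ generic}}\gamma_\sigma(\chi)P_\sigma .
\]

\begin{lemma}\label{plancherel}
Let $X,Y\in\rho$ have the same weight $s\ne0$, and let $\tau$ be generic. Then
\begin{align}
\langle\Gamma_\chi X,Y\rangle&=\sum_{x\ne0}\chi(s^2x)\langle\rho(t(x)w)X,Y\rangle,\label{gammaentry}\\
\langle P_\tau X,Y\rangle&=\frac{d_\tau}{p^2-1}\langle X,Y\rangle+c_\tau\sum_\chi\overline{\gamma_\tau(\chi)}\langle\Gamma_\chi X,Y\rangle,\label{projentry}
\end{align}
where $c_\tau=pd_\tau/((p-1)(p^2-1))\asymp p^{-1}$.
\end{lemma}
\begin{proof}
One-dimensional representations have no vectors of weight $s$. So we may assume that $\rho=\sigma$ is generic and $X=Y=\xi_s$. Then \eqref{gammaentry} follows from \eqref{besselentry}.

For \eqref{projentry}, apply Schur orthogonality to the matrix coefficients of $\xi_1$ in $\sigma$ and in $\tau$. They agree and have modulus one on $U$. They vanish on $B\setminus U$. Each double coset $Ut(y)wU$ has $p^2$ elements. Therefore
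\[
\mathbf 1_{\sigma=\tau}=\frac{d_\tau}{p(p^2-1)}\Big(p+p^2\sum_{y\ne0}j_\sigma(y)j_\tau(y)\Big).
\]
Parseval's identity on $\F_p^\times$ completes the proof.
\end{proof}

\subsection{The reciprocity formula}
Fix a generic $\pi$ with parameter $(E,\theta)$. For $\alpha,\beta\in\F_p^\times$ put
\[
I_\chi(\alpha,\beta)=\sum_{x\ne0}\chi(x)j_\pi(x\alpha)j_\pi(x\beta),\qquad
\kappa(\chi)=p^{-2}\mathfrak g(\theta^2\chi_E)\mathfrak g(\chi_E).
\]
Let $\mathcal S=\{1,\nu^2,\nu^{-2}\}$ if $E$ is split, and $\mathcal S=\{1\}$ otherwise. The following identity is a finite field form of Euler's hypergeometric transformation.

\begin{lemma}\label{reciprocity}
For $\chi\notin\mathcal S$ and $\alpha\ne\beta$, we have
\[
I_\chi(\alpha,\beta)=\kappa(\chi)\,\bar\chi\big((\alpha-\beta)^2\big)\,I_{\bar\chi}(\alpha,\beta).
\]
\end{lemma}
\begin{proof}
Put $r=\alpha/\beta\neq1$ and $\mathcal C=\{y\in E:\Nm y=r,\ y-1\in E^\times\}$. By \eqref{bessel}, for either choice of sign,
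\[
j_\pi(x\beta)=\epsilon_\pi p^{-1}\sum_{\Nm z=x\beta}\theta(z)^{\pm1}\ee(-\Tr z).
\]
Write the variable in the sum for $j_\pi(x\alpha)$ as $yz$. We obtain
\[
I_\chi(\alpha,\beta)=p^{-2}\bar\chi(\beta)\sum_{\Nm y=r}\theta(y)\sum_{z\in E^\times}\Theta(z)\ee(\Tr((y-1)z))
\]
for both $\Theta=\chi_E$ and $\Theta=\theta^2\chi_E$. Note that $y\neq1$. If $E$ is split, then $\Theta$ is nontrivial on both factors, so the inner sum vanishes unless $y\in\mathcal C$. Hence in all cases
\begin{equation}\label{twoways}
I_\chi(\alpha,\beta)=p^{-2}\bar\chi(\beta)\mathfrak g(\Theta)\sum_{y\in\mathcal C}\theta(y)\overline{\Theta(y-1)} .
\end{equation}

For $y\in\mathcal C$ define
\[
y^*=1+\frac{1-r}{\bar y-1}=-\bar y\,\frac{y-1}{\bar y-1}.
\]
These two expressions show that $y\mapsto y^*$ is an involution of $\mathcal C$, and that
\[
\theta(y^*)=\overline{\theta(y)}\,\theta(y-1)^2,\qquad \chi_E(y^*-1)=\chi\big((1-r)^2\big)\overline{\chi_E(y-1)} .
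\]
Take $\Theta=\theta^2\chi_E$ in \eqref{twoways}, change the variable to $y^*$, and then conjugate it. This gives
\[
I_\chi(\alpha,\beta)=p^{-2}\bar\chi\big(\beta(1-r)^2\big)\mathfrak g(\theta^2\chi_E)\sum_{y\in\mathcal C}\theta(y)\chi_E(y-1).
\]
By \eqref{twoways} for $\bar\chi$, with $\Theta=\bar\chi_E$, the last sum equals $p^2\bar\chi(\beta)I_{\bar\chi}(\alpha,\beta)/\mathfrak g(\bar\chi_E)$. Finally $\mathfrak g(\chi_E)\mathfrak g(\bar\chi_E)=p^2$, because $\chi\neq1$ and $\Nm(-1)=1$.
\end{proof}

\section{The proof of Proposition \ref{torus}}\label{sec:4}

For irreducible $\sigma$ put $\omega_\sigma(k)=\Av_{t\in T}\tr\sigma(kt)$. This function is real and bi-invariant under $T$, and $|\omega_\sigma|\le\dim\sigma^T\le2$. For primitive $\sigma$ it equals $\langle\sigma(k)v^\circ,v^\circ\rangle$. Hence both squared norms in the proposition equal
\begin{equation}\label{triple}
d_\tau\,\Av_k\,\omega_\tau(k)\omega_\pi(k)^2 .
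\end{equation}
Since $\Av_k\omega_\pi(k)^2=1/d_\pi$, the case $d_\tau=1$ is clear. Assume that $\tau$ is generic.

The $2(p-1)$ elements of the normalizer of $T$ contribute $O(p^{-1})$ to \eqref{triple}. For $x\ne0$ we have $\omega_\pi(n(x))=-1/(p-1)$, and $\pi(w)v^\circ=\pm v^\circ$. So $|\omega_\pi|=1/(p-1)$ on the other $O(p^2)$ elements with a zero entry. They contribute $O(p^{-2})$.

It remains to treat the elements with no zero entry. Suppose first that $\tau=\St$. Its character is the number of fixed points on $\mathbb P^1(\F_p)$ minus one. For such an element $k$, the equation $ktx=x$ has one solution $t\in T$ if $x\notin\{0,\infty,k0,k\infty\}$, and none otherwise. Thus $\omega_\St(k)=-2/(p-1)$, and the contribution is $O(1/d_\pi)$.

Now let $\tau$ be primitive. The elements in question form the double cosets $Tn(y)wn(1)T$ with $y\ne0,1$, each of size $(p-1)^2$. By \eqref{besselentry} and \eqref{bessel},
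\[
\omega_\pi(n(y)wn(1))=\frac1{p-1}\sum_{a,b\ne0}\ee(a+by)j_\pi(ab)=\frac{\epsilon_\pi p^{1/2}}{p-1}H(E_\pi,\theta_\pi;y).
\]
The same formula holds for $\tau$. By \eqref{three}, the contribution is $O(p^{-3/2}\cdot p^{1/2})$. This proves the proposition. \qed

\section{The proof of Proposition \ref{arbitrary}}\label{sec:5}

We prove an operator inequality, which can then be multiplied over the primes dividing $q$. Let $\rho=\pi\otimes\bar\pi$. Define the partial transpose $P_\tau^\sharp$ on $\rho$ by
\[
\langle P_\tau^\sharp(v_1\otimes\bar v_4),v_3\otimes\bar v_2\rangle=\langle P_\tau(v_1\otimes v_2),v_3\otimes v_4\rangle .
\]
It is self-adjoint and commutes with the group. It also satisfies
\begin{equation}\label{cross}
\|P_\tau(v\otimes v)\|^2=\langle P_\tau^\sharp(v\otimes\bar v),v\otimes\bar v\rangle .
\end{equation}
In the next three lemmas, $\pi$ and $\tau$ are primitive representations of $G_p$.

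\begin{lemma}\label{apriori}
We have $\|P_\tau^\sharp\|\ll1$.
\end{lemma}
\begin{proof}
Use an orthonormal basis of $\pi$ to write tensors as matrices, with the Hilbert--Schmidt norm. Let $\Phi_1,\dots,\Phi_m$ be an orthonormal basis of $P_\tau(\pi\otimes\pi)$, so that $m\ll p$. Then
\[
\langle P_\tau^\sharp X,Y\rangle=\sum_i\sum_{b,b'}(\Phi_i^*X)_{bb'}\overline{(\Phi_i^*Y)_{b'b}} .
\]
The operator $\sum_i\Phi_i\Phi_i^*$ is a partial trace of $P_\tau$. It commutes with $\pi$, so it is the scalar $m/d_\pi$. By Cauchy--Schwarz, $\|P_\tau^\sharp\|\le m/d_\pi$.
\end{proof}

\begin{lemma}\label{eigen}
Let $\sigma$ be generic. Every eigenvalue of $P_\tau^\sharp$ on the $\sigma$-isotypic component of $\rho$ equals $\lambda_\sigma+O(p^{-1/2})$, where
\[
\lambda_\sigma=c_\tau\sum_\chi\kappa(\chi)\overline{\gamma_\tau(\chi)\gamma_\sigma(\chi)} .
\]
\end{lemma}
\begin{proof}
On $\rho$ consider
\[
\mathcal D=c_\tau\sum_\chi\kappa(\chi)\overline{\gamma_\tau(\chi)}\,\Gamma_{\bar\chi}.
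\]
It has norm $O(1)$ and acts by $\lambda_\sigma$ on the $\sigma$-isotypic component. Let $R$ be the projection onto the span of the vectors $\xi_a\otimes\bar\xi_b$ with $a\neq b$. We first show that
\begin{equation}\label{compress}
\|R(P_\tau^\sharp-\mathcal D)R\|\ll p^{-1/2}.
\end{equation}

All these operators preserve weights, so we fix a weight $u\ne0$. The corresponding basis vectors are $X_a=\xi_a\otimes\bar\xi_{a-u}$, with $a\ne0,u$. Given two indices $a,a'$, put
\[
b=a'-u,\qquad b'=a-u,\qquad s=a+b=a'+b'.
\]
Then $aa'-bb'=su$, and
\[
\langle P_\tau^\sharp X_a,X_{a'}\rangle=\langle P_\tau(\xi_a\otimes\xi_b),\xi_{a'}\otimes\xi_{b'}\rangle .
\]
Write $I_\chi=I_\chi(aa',bb')$. By \eqref{besselentry} and \eqref{gammaentry},
\begin{align}
\langle\Gamma_\chi X_a,X_{a'}\rangle&=\chi(u^2)I_\chi,\label{uchannel}\\
\langle\Gamma_\chi(\xi_a\otimes\xi_b),\xi_{a'}\otimes\xi_{b'}\rangle&=\chi(s^2)I_\chi\qquad(s\ne0).\label{schannel}
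\end{align}
We split the matrix of $P_\tau^\sharp-\mathcal D$ into two parts.

\emph{Entries with $s\ne0$.} For $\chi\notin\mathcal S$, Lemma \ref{reciprocity} gives $\chi(s^2)I_\chi=\kappa(\chi)\bar\chi(u^2)I_{\bar\chi}$. By \eqref{projentry}, \eqref{uchannel} and \eqref{schannel}, the entry is therefore
\[
\frac{d_\tau}{p^2-1}\mathbf 1_{a=a'}+c_\tau\sum_{\chi\in\mathcal S}\overline{\gamma_\tau(\chi)}\Big(\chi(s^2)I_\chi-\kappa(\chi)\bar\chi(u^2)I_{\bar\chi}\Big).
\]
Since $\Gamma_\chi$ is a contraction, \eqref{uchannel} gives $\sum_{a,a'}|I_\chi|^2\le p$ for every $\chi$. So this part has Hilbert--Schmidt norm $O(p^{-1/2})$.

\emph{Entries with $s=0$.} There is at most one in each row and each column, so it suffices to bound them individually. Here $b=-a$ and $b'=-a'$.

The $p-1$ vectors $\xi_a\otimes\xi_{-a}$ are orthonormal, fixed by $U$, and permuted transitively by $T$. The $U$-fixed subspace of $P_\tau(\pi\otimes\pi)$ has dimension $O(1)$. Hence $\|P_\tau(\xi_a\otimes\xi_{-a})\|^2\ll p^{-1}$, and the entry of $P_\tau^\sharp$ is $O(p^{-1})$.

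For $\mathcal D$, note that $|I_\chi|=|I_\chi(1,1)|$ because $aa'=bb'$. Moreover
\[
\sum_\chi|I_\chi(1,1)|^2=(p-1)\sum_{x\neq0}j_\pi(x)^4\le4 .
\]
By Cauchy--Schwarz, the entry of $\mathcal D$ is $O(p^{-1/2})$. This proves \eqref{compress}.

Now let $X$ be a unit eigenvector of $P_\tau^\sharp$ in the $\sigma$-isotypic component, with eigenvalue $\lambda$. Let $Q$ be the projection onto $\pi^U$, and $Q_0$ the projection onto $\rho^U$. Then $1-R\le Q\otimes1+1\otimes\bar Q+Q_0$. By Schur's lemma,
\[
\Av_k\|(1-R)\rho(k)X\|^2\le\frac4{d_\pi}+\frac2{d_\sigma}.
\]
After replacing $X$ by a translate, we may assume that $\|(1-R)X\|\ll p^{-1/2}$. Lemma \ref{apriori} and \eqref{compress} then give
\[
\lambda-\lambda_\sigma=\langle(P_\tau^\sharp-\mathcal D)X,X\rangle\ll p^{-1/2}.\qedhere
\]
\end{proof}

Let $\mathcal A_p$ be the projection of $\rho$ onto the sum of its one-dimensional subrepresentations. If $(\pi,\tau)$ is resonant, define a positive operator $\mathcal B_p$ by
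\[
\langle\mathcal B_pX,X\rangle=p\sum_{\delta\in\{\delta^+,\delta^-\}}\Av_k|\langle X,\rho(k)(\delta\otimes\bar\delta)\rangle|^2 .
\]
Otherwise put $\mathcal B_p=0$.

\begin{lemma}\label{operator}
There is an absolute constant $C$ such that
\[
|P_\tau^\sharp|\le C(p^{-1/2}+\mathcal A_p+\mathcal B_p).
\]
\end{lemma}
\begin{proof}
For generic $\sigma$ we have
\begin{align*}
\kappa(\chi)&=p^{-1/2}\sum_x\chi(x)\Kl(E_\pi\times E_\pi,\theta_\pi^2\otimes1;x),\\
\gamma_\tau(\chi)\gamma_\sigma(\chi)&=\epsilon_\tau\epsilon_\sigma p^{-1/2}\sum_x\chi(x)\Kl(E_\tau\times E_\sigma,\theta_\tau\otimes\theta_\sigma;x).
\end{align*}
By Parseval's identity and \eqref{two}, $\lambda_\sigma\ll p^{-1/2}$ unless
\[
\{\vartheta_\pi^2,\vartheta_\pi^{-2},1,1\}=\{\vartheta_\tau,\vartheta_\tau^{-1},\vartheta_\sigma,\vartheta_\sigma^{-1}\}.
\]
Since $\vartheta_\tau\ne1$, this equality forces $\sigma=\St$ and $\vartheta_\tau=\vartheta_\pi^{\pm2}$. In particular $\vartheta_\pi^2\ne1$. So either $\pi$ is cuspidal or $(\pi,\tau)$ is resonant. By Lemmas \ref{apriori} and \ref{eigen}, it remains to show that $P_\St\le C\mathcal B_p$ on $\rho$ in these two cases.

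Identify $\rho$ with $\operatorname{End}(\pi)$. Then $\rho^B$ is the commutant of $B$. The only irreducible representations with a $B$-fixed vector are $1$ and $\St$, and in each the fixed space is a line. If $\pi$ is cuspidal, it is irreducible under $B$. Then $\rho^B=\mathbb C\,\mathrm{Id}$ and $P_\St=0$.

If $\pi$ is a principal series, then $\rho^B$ is spanned by $\mathrm{Id}$ and the two vectors $\delta^\pm\otimes\overline{\delta^\pm}$. So the $B$-fixed part of the $\St$-isotypic component is spanned by
\[
Y^\pm=\delta^\pm\otimes\overline{\delta^\pm}-d_\pi^{-1}\mathrm{Id}.
\]
Their Gram matrix has eigenvalues $1$ and $1-2/d_\pi\geq1/2$. Averaging the projection onto their span over $G_p$ gives $p^{-1}P_\St$. Hence
\[
\|P_\St X\|^2\le2p\sum_\pm\Av_k|\langle X,\rho(k)Y^\pm\rangle|^2\le2\langle\mathcal B_pX,X\rangle .
\]
The last step uses that $k\mapsto\langle X,\rho(k)Y^\pm\rangle$ has mean zero.
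\end{proof}

We now pass to $G_q$. Let $\pi=\bigotimes\pi_p$ and $\tau=\bigotimes\tau_p$ be irreducible, with primitive factors for $p\ge5$. For $p=2,3$ there are only finitely many representations, so Lemma \ref{operator} holds trivially with $\mathcal B_p=0$. For $h\mid q$ put $\mathcal A_h=\bigotimes_{p\mid h}\mathcal A_p$, acting as the identity at the other primes. Define $\mathcal B_r$ for $r\mid q_2$ in the same way. We have
\begin{equation}\label{onedim}
\|\mathcal A_h(v\otimes\bar v)\|^2\ll q^\varepsilon h^{-1}\|v\|^4 .
\end{equation}
Indeed, $G_h$ has $O(q^\varepsilon)$ characters. By Schur's lemma, the eigenspace of each in $\operatorname{End}(\pi_h)$ is zero or is spanned by the unit vector $d_{\pi_h}^{-1/2}W$, with $W$ unitary. Contracting $v\otimes\bar v$ with $W$ gives a partial trace of an operator of trace norm $\|v\|^2$. Its Hilbert--Schmidt norm is therefore at most $\|v\|^2$.

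Let $r\mid q_2$, $k\in G_r$ and $\delta=\bigotimes_{p\mid r}\delta_p^{\pm}$, with any choice of signs. Define $v[k,\delta]\in\pi_{q/r}$ by
\[
\langle\phi,v[k,\delta]\rangle=\langle\pi_r(k)\delta\otimes\phi,v\rangle\qquad(\phi\in\pi_{q/r}).
\]
Put $\beta_r(v)=\max_{k,\delta}\|v[k,\delta]\|^2$. Then $\beta_r(v)\le\beta_1(v)=\|v\|^2$.

\begin{lemma}\label{tensor}
For every $v\in\pi$, we have
\[
\|P_\tau(v\otimes v)\|^2\ll q^\varepsilon\|v\|^2\sum_{r\mid q_2}(r/q)^{1/2}\beta_r(v).
\]
If $q$ is prime, the factor $q^\varepsilon$ may be omitted.
\end{lemma}
\begin{proof}
We have $P_\tau^\sharp=\bigotimes P_{\tau_p}^\sharp\le\bigotimes|P_{\tau_p}^\sharp|$. Inequalities between positive operators can be tensored. So \eqref{cross} and Lemma \ref{operator} give
\[
\|P_\tau(v\otimes v)\|^2\ll q^\varepsilon\sum_{\substack{\ell hr=q\\ r\mid q_2}}\ell^{-1/2}\langle\mathcal A_h\mathcal B_r(v\otimes\bar v),v\otimes\bar v\rangle .
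\]
By the definition of $\mathcal B_r$ and by \eqref{onedim} for $G_{q/r}$, the inner product equals
\[
r\sum_\delta\Av_{k\in G_r}\big\|\mathcal A_h\big(v[k,\delta]\otimes\overline{v[k,\delta]}\big)\big\|^2\ll\frac{q^\varepsilon r}h\sum_\delta\Av_{k\in G_r}\|v[k,\delta]\|^4 .
\]
Since $\Av_k\|v[k,\delta]\|^2=\|v\|^2/d_{\pi_r}$, this is $O(q^\varepsilon h^{-1}\|v\|^2\beta_r(v))$. Finally $\ell^{-1/2}h^{-1}\le(r/q)^{1/2}$. Each factor $q^\varepsilon$ above arises from one bounded factor for each prime dividing $q$, which gives the last assertion.
\end{proof}

The case $q=p$, $q_2=1$ is Proposition \ref{arbitrary}.

\section{The mass of a newform on a fibre}\label{sec:6}

We return to the vectors $v_z$ in \eqref{fibre}.

\begin{lemma}\label{mass}
Uniformly for $z\in\mathbb H$, we have $\|v_z\|^2\ll q^\varepsilon$.
\end{lemma}
\begin{proof}
The function $m(z)=\|v_z\|^2=\Av_k|\varphi_f(z,k)|^2$ is invariant under $\SL(2,\mathbb Z)$ and has mean one on $\X$. Write
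\[
\varphi_f(z,k)=\sum_{n\ne0}c(n,k)\sqrt y\,K_{it_f}(2\pi|n|y/q)e^{2\pi inx/q},\qquad A(n)=\Av_k|c(n,k)|^2 .
\]
For positive integers $n_1\mid q^\infty$ and $n_2$ coprime to $q$, we have
\[
A(\pm n_1n_2)=A(n_1)\lambda_f(n_2)^2 .
\]
This follows from the factorization of the Whittaker function. At the primes dividing $q$, the factor $t(\pm n_2)$ is absorbed by the average over $k$.

Put $m_0(y)=\int_0^1m(x+iy)\dd x$ and $D(s)=\sum_{n\mid q^\infty}A(n)n^{-s}$. For $s>1$,
\[
\mathcal R(s):=\int_0^\infty m_0(y)y^{s-2}\dd y=q^s\,\mathcal G(s)D(s)L_q(s),
\]
where $\mathcal G(s)=2\int_0^\infty K_{it_f}(2\pi y)^2y^{s-1}\dd y$. The eigenvalue is bounded, and $|\operatorname{Im}t_f|\le1/4$ by Selberg's theorem. So $\mathcal G(s)\asymp1$ for $1\le s\le2$.

By the Rankin--Selberg method on $\X$, we have $(s-1)\mathcal R(s)\to1$ as $s\to1^+$. As $D$ is nonincreasing, Lemma \ref{rs} gives $D(1+\varepsilon)\ll q^{-1+\varepsilon}$. Using Lemma \ref{rs} again, we get $\mathcal R(1+\varepsilon)\ll q^{3\varepsilon}$.

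We may assume that $y=\operatorname{Im}z\ge\sqrt3/2$. Apply the mean value inequality to each eigenfunction $\varphi_f(\cdot,k)$ on the hyperbolic disc of radius one about $z$, and average over $k$. The disc has Euclidean width at most $4y$ and lies between the heights $y/3$ and $3y$. Therefore
\[
m(z)\ll y\int_{y/3}^{3y}m_0(y')\frac{\mathrm dy'}{y'^2}\ll\mathcal R(1+\varepsilon)\ll q^{3\varepsilon}.\qedhere
\]
\end{proof}

\begin{lemma}\label{beta}
Uniformly for $z\in\mathbb H$ and $r\mid q_2$, we have
\[
\beta_r(v_z)\ll q^\varepsilon\min\{1,\,qr^{-4/3}\}.
\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{mass}. For the second, fix $\delta$ and consider the unit vector
\[
\phi=\delta\otimes\bigotimes_{p\mid q/r}v_p^\circ\in\pi .
\]
For $k\in G_r$, \eqref{fibre} and Schur orthogonality give
\begin{equation}\label{contraction}
d_{\pi_r}\|v_z[k,\delta]\|^2=\Av_{k'\in G_{q/r}}|\phi(z,kk')|^2\le\|\phi\|_\infty^2 .
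\end{equation}

For $p\mid r$, an upper triangular matrix modulo $p$ with diagonal $(a,b)$ acts on $\phi$ by $\nu_p(a/b)$, where $\nu_p^2\ne1$. Let $\chi$ be the finite order Hecke character of conductor $r$ that restricts to $\nu_p$ on $\mathbb Z_p^\times$ for each $p\mid r$. Put $\phi'=\phi\cdot(\chi\circ\det)$, a vector in $\Pi\otimes\chi$.

At $p\mid r$ the same matrix acts on $\phi'$ by $\nu_p(a)^2$. So $\phi'$ is fixed by the matrices with bottom row $(0,1)$ modulo $p$. The central character is ramified at $p$. Hence the local conductor is $p$, and $\phi'$ is the local newvector. At $p\mid q/r$ the twist is unramified, and $\phi'$ is still a translate of the newvector.

Thus $\phi'$ is a right translate of a normalized newform of level $r(q/r)^2$, whose nebentypus has conductor $r$. Lemma \ref{saha}, with $N_0=q/r$ and $N_1=q$, gives
\[
\|\phi\|_\infty=\|\phi'\|_\infty\ll q^{1/2+\varepsilon}r^{-1/6}.
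\]
Insert this in \eqref{contraction} and use $d_{\pi_r}\ge r$.
\end{proof}

\section{The proof of Theorem \ref{joint} and Theorem \ref{fourth}}\label{sec:7}

\begin{proof}[Proof of Theorem \ref{joint}]
Let $\pi$ and $\tau$ be attached to $f$ and $g$, and fix $z$. By \eqref{fibre},
\[
\varphi_f(z,k)^2=d_\pi\langle(\pi\otimes\pi)(k)(\varphi_f\otimes\varphi_f),v_z\otimes v_z\rangle .
\]
The function $\varphi_g(z,\cdot)$ is a real-valued matrix coefficient of $\tau$. So only the $\tau$-isotypic part of $\varphi_f(z,\cdot)^2$ correlates with it. By Cauchy--Schwarz and \eqref{schur},
\[
|\Av_k\varphi_f(z,k)^2\varphi_g(z,k)|^2\le\frac{d_\pi^2}{d_\tau}\|P_\tau(\varphi_f\otimes\varphi_f)\|^2\,\|P_\tau(v_z\otimes v_z)\|^2\,\Av_k\varphi_g(z,k)^2 .
\]
Proposition \ref{torus}, applied at each prime $p\geq5$ dividing $q$, gives
\[
d_\pi^2d_\tau^{-1}\|P_\tau(\varphi_f\otimes\varphi_f)\|^2\ll q^\varepsilon .
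\]
Now apply Lemma \ref{tensor}, Lemma \ref{mass} for both $f$ and $g$, and Lemma \ref{beta}. We get
\[
|\Av_k\varphi_f(z,k)^2\varphi_g(z,k)|^2\ll q^\varepsilon\sum_{r\mid q_2}(r/q)^{1/2}\min\{1,qr^{-4/3}\}.
\]
Each term is at most $(q_2/q)^{1/2}=q_1^{-1/2}$. As a function of $r>0$, the term is largest at $r=q^{3/4}$, so it is also at most $q^{-1/8}$. Take square roots and integrate against $\psi$, using \eqref{unfold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourth}]
Put $X=v_z\otimes\bar v_z$. Decompose $|\varphi_f(z,\cdot)|^2$ into isotypic components under $G_q$. By \eqref{fibre} and \eqref{schur},
\[
\Av_k|\varphi_f(z,k)|^4\le\sum_\sigma\frac{d_\pi^2}{d_\sigma}\|P_\sigma(\varphi_f\otimes\overline{\varphi_f})\|^2\,\|P_\sigma X\|^2 .
\]
Let $h(\sigma)$ be the product of the primes $p\mid q$ for which $\sigma_p$ is one-dimensional. By Proposition \ref{torus}, the coefficient of $\|P_\sigma X\|^2$ is $O(q^\varepsilon h(\sigma))$. Hence \eqref{onedim} and Lemma \ref{mass} give
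\[
\Av_k|\varphi_f(z,k)|^4\ll q^\varepsilon\sum_{h\mid q}h\,\|\mathcal A_hX\|^2\ll q^\varepsilon\|v_z\|^4\ll q^\varepsilon .
\]
The theorem follows from \eqref{unfold}.
\end{proof}

\end{document}
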